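# The Ohno–Nakagawa reflection theorem for pairs of quadratic forms in any odd number of variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove O'Dorney's conjectured reflection theorem for pairs of $n$-ary quadratic forms, for every odd $n$, over every number field, and for every resolvent of nonzero discriminant. The case $n=3$ makes the quartic Ohno–Nakagawa theorem unconditional over all number fields.

## 1. Introduction

O'Dorney [O1] showed that reflection theorems of Ohno–Nakagawa type follow from Fourier identities for local lattice counts. He proved these identities for quadratic and cubic forms. The last row of his Table 1 is an infinite family, stated there as a conjecture that "seems far from the reach of current methods". We prove it.

Let $\sigma\tau=2$. An integral symmetric matrix is *$\sigma$-even* if its diagonal entries are divisible by $\sigma$. For a matrix of size $n$, put $d(M)=(-1)^{n(n-1)/2}\det M$.

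Let $F$ be a binary form of odd degree $n$ and nonzero discriminant over a field $K$ of characteristic not 2. Let $L$ be its étale algebra, and put
$$H_F=\ker\big(N:L^\times/L^{\times2}\to K^\times/K^{\times2}\big).$$
The $\mathrm{SL}_n(K)$-orbits of pairs of symmetric matrices with $d(xA-yB)=\sigma F(x,y)$ correspond bijectively to the classes $\delta\in H_F$ [Wo, BGW]. The class is characterized as follows: at the root of $F$ over $L$, the matrix $(-1)^{(n-1)/2}\operatorname{adj}(xA-yB)$ has the form $\delta zz^T$. This description is compatible with the action of $\mathrm{GL}_2(K)$ on pairs.

Over a number field, let $h^\sigma(F)$ count the $\mathrm{SL}_n(\mathcal O_K)$-orbits of such pairs with $A,B$ both $\sigma$-even, each weighted by $1/|\mathrm{Stab}|$. Let $h^\sigma_+(F)$ count those with $\delta$ totally positive.

**Theorem 1.** *Let $K$ be a number field, $\sigma\tau=2$ in $\mathcal O_K$, and $n$ odd. For every $F$ as above,*
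$$h^\sigma(F)=2^{-r_\infty}\,|N_{K/\mathbb Q}\tau|^{\,n-1}\,h^\tau_+(F).$$
*Here each complex place contributes $n-1$ to $r_\infty$, and each real place contributes the number of pairs of nonreal roots of $F$.*

After dividing the matrices on the two sides by $\sigma$ and $\tau$, this is Conjecture 1.10 of [O2].

Over a nonarchimedean local field, let $\ell^\sigma_F(\delta)$ be the number of lattices of volume one in $K^n$ on which a pair in the orbit $\delta$ is $\sigma$-even. Using the Hilbert symbol of $L$, put
$$\widehat\phi(\xi)=\frac{2}{|\mu_2(L)|}\sum_{\delta\in H_F}\phi(\delta)\,(\delta,\xi).$$

**Theorem 2.** *Let $K$ be a nonarchimedean local field of characteristic not 2, with any residue characteristic, and let $\sigma\tau=2$ in its ring of integers. For all odd $n$ and all $F$,*
$$\widehat{\ell^\tau_F}=|\sigma|^{1-n}\,\ell^\sigma_F .$$

**Previous results.** The best results I know are those of [O2].

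* For $n\ge5$, Theorem 1 was known when $K$ is unramified at 2 and $\operatorname{disc}F$ is cubefree and prime to 2.
* For $n=3$ over $\mathbb Q$, it was conjectured by Nakagawa [N], who proved it for cubic rings of squarefree index. O'Dorney proved the case $n=3$ when $K$ is unramified at 2 or the cubic ring is maximal above 2. In general he reduced it to identities verified only by a Monte Carlo test.

Theorem 2 for $n=3$ is the statement "Local Quartic O-N" of [O2], so the results deduced from it there become unconditional.

**Method.** For monic $F$, we let the degree vary and show that the two sides give eigenfunctions of one positive symmetric operator. A Perron–Frobenius argument identifies them (§§3–5). General $F$ is handled by an uncertainty principle for the determinant (§6). Both steps assume a large residue field, and §7 removes this assumption.

Proving lattice-count identities by Fourier transforms and uncertainty principles follows the spirit of Beuzart-Plessis [BP]. Mao and Wan [MW] recently applied his method to a different identity for self-dual lattices at odd primes. The block pencils in §4.2 generalize those of [BSW, S].

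## 2. Preliminaries

Until §8, $K$ is local, with integers $\mathcal O$, uniformizer $\pi$, and residue field $\mathbb F_q$ of characteristic $p$. Fix an additive character $\psi$ of conductor $\mathcal O$. Coordinate spaces have the Haar measure giving their integral points volume one. We write $M[y]=y^TMy$, use $\sim$ for equality of square classes, and put $\eta_n=\prod_{i=1}^n(1-q^{-i})$. The space of polynomials of degree at most $r$ is $\mathcal P_r$.

The letters $f,g$ denote monic separable polynomials of degrees $n,m$. In §§2–5 either parity is allowed unless specified. Null sets are ignored in integrals.

### 2.1. Pencils

A *pencil* is a pair $v=(A,B)$ of symmetric matrices. Write $v(x)=xA-B$, and write $v|_\Lambda$ for its Gram matrices on a lattice $\Lambda$. Put
$$L_f=K[x]/(f)=K[\theta_f],\qquad C_f=L_f^\times/L_f^{\times2},\qquad e_f=|\mu_2(L_f)|.$$
Then $|C_f|=e_f^2|2|^{-n}$. If $A^{-1}B$ has characteristic polynomial $f$, then for a unique $\alpha\in C_f$ the pencil is isomorphic to the pair of forms
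$$\operatorname{tr}\big(\alpha yz/f'(\theta_f)\big),\qquad \operatorname{tr}\big(\alpha\theta_f yz/f'(\theta_f)\big)$$
on $L_f$. We say it has *type* $(f,\alpha)$. We have $d(A)\sim N\alpha$, and Lagrange interpolation gives
$$\operatorname{adj}v(\theta_f)[Az]=\det A\cdot\alpha z^2\qquad(z\in K^n\cong L_f).\tag{2.1}$$
For odd $n$ it follows that $\delta=d(A)\alpha$. If moreover $\alpha\in K^\times$, the polynomials of degree less than $(n-1)/2$ are isotropic for both forms.

The pencils with a given separable determinant form a single closed $\mathrm{SL}_n$-orbit with finite stabilizer, so the orbit map is finite. Hence the entries of $h\in\mathrm{SL}_n(\bar K)$ are bounded polynomially by those of $hvh^T$, locally uniformly in $v$. Lattice counts are therefore finite and locally constant, and:

**(F)** For $k\ge0$, the number of lattices of volume $q^{-k}$ on which $v$ has entries in a given compact set is $O(q^{Ck})$.

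Let $\Phi$ be $\mathrm{GL}_n(\mathcal O)$-invariant. Push forward $\Phi\,dv$ from the slice $|\det A|=|c|$ to the space of types. Its density with respect to $df$ times counting measure is
$$\eta_n|2|^n|c|^{n+1}e_f^{-1}\sum_{\Lambda:\ |\det A|_\Lambda|=|c|}\Phi(v|_\Lambda).\tag{2.2}$$
Indeed, the stabilizer has order $e_f$. At $A=1$, $B=\operatorname{diag}(\theta_i)$, the Jacobian in the group and eigenvalue coordinates is $\pm2^n\prod_{i<j}(\theta_i-\theta_j)$. The product is absorbed by $df$, and equivariance gives the factor $|c|^{n+1}$.

### 2.2. Even forms

For an $\mathcal O$-order $R$, put $U_\sigma(R)=R^{\times2}\big(R^\times\cap(1+\sigma^2R)\big)$. Put $\mathcal U=U_\sigma(\mathcal O)K^{\times2}$. In $\mathcal O[x]$ we have $y^2\equiv z^2\pmod{\sigma^2}$ if and only if $y\equiv z\pmod\sigma$. Hence
$$\operatorname{vol}U_\sigma(\mathcal O)=(1-q^{-1})|\sigma|,\qquad [U_\sigma(\mathcal O):\mathcal O^{\times2}]=2/|\tau|.$$
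The annihilator of $\mathcal O^\times$ under the Hilbert symbol is $U_2(\mathcal O)K^{\times2}\subset\mathcal U$.

**(E)** A $\sigma$-even matrix over $R$ of odd size has determinant in $\sigma R$. If the determinant lies in $\sigma R^\times$, the matrix is equivalent to $M_0\perp\langle\sigma u\rangle$ with $M_0$ unimodular and $u\in R^\times$. A unimodular $\sigma$-even matrix $M_0$ of even size has $d(M_0)\in U_\sigma(R)$.

To see this, note that each term of an odd determinant either contains a diagonal entry or pairs with the term of the inverse permutation. If $\sigma$ is not a unit, split off unimodular binary blocks over each local factor of $R$ until all remaining entries are nonunits. If $\sigma$ is a unit, split off a vector of unit length.

Let $S_m^\sigma$ be the lattice of $\sigma$-even matrices over $\mathcal O$. Its dual under $\psi(\frac12\operatorname{tr}XY)$ is $S_m^\tau$. Call a $\sigma$-even pencil *good* if $|\det A|=1$ in even size, or $|\det A|=|\sigma|$ in odd size.

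Goodness depends only on $A$ modulo $\pi S^\sigma_m$. In odd size with $\sigma$ a nonunit, it says that $\bar A$ has corank one and $A[y]/\sigma$ is a unit for $y$ lifting a nonzero kernel vector. The standard counts of symmetric and alternating matrices [M] give, in all cases,
$$p_m:=\Pr(\text{good})=\prod_{i\le m,\ i\text{ odd}}(1-q^{-i}),\qquad \frac{p_m}{\eta_m}\longrightarrow I:=\prod_{i\ge1}(1-q^{-2i})^{-1}.$$

### 2.3. Integrability

**Lemma 2.1.** *Let $t_0\ge\dots\ge t_r=0$. There are $q^{\sum t_i}$ lattices $M\subset\mathcal P_r$ such that $x(M\cap\mathcal P_{r-1})\subset M$ and the coefficients of $x^i$ in $M\cap\mathcal P_i$ form the ideal $\pi^{t_i}\mathcal O$.*

*Proof.* Given $M\cap\mathcal P_{i-1}$, the next generator $y_i$ must satisfy $\pi^{t_{i-1}-t_i}y_i\equiv xy_{i-1}$ modulo that lattice. This leaves $q^{i(t_{i-1}-t_i)}$ choices. ∎

Consider lattices in $K^m$ with elementary divisors $\pi^{\mu_i}$, where $\sum\mu_i=0$. Put $\Delta(\mu)=\sum_{i<j}|\mu_i-\mu_j|$ and $|\mu|=\sum|\mu_i|$. There are at most $q^{\Delta(\mu)}\prod_{j\ne0}\eta_{m_j}^{-1}$ such lattices, where $m_j$ is the multiplicity of $j$ in $\mu$. A random element of $S_m^\sigma$ is $\sigma$-even on a given one with probability
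$$q^{-\frac12\sum_{i\le j}|\mu_i+\mu_j|}\le q^{-(\Delta(\mu)+|\mu|)/2}.\tag{2.3}$$
The inequality holds because $|s+t|-|s-t|=2\operatorname{sgn}(st)\min(|s|,|t|)$ is a positive semidefinite kernel.

A *slice function* is a Schwartz function on pencils, supported where $|\det A|$ takes one nonzero value.

**Lemma 2.2.**

(a) *For random $w\in(S_m^\sigma)^2$, let $N(w)$ count the volume-one lattices on which $w$ is $\sigma$-even. Then $\mathbb EN\le1+O(1/q)$, with an absolute constant. Also $\mathbb EN^{1+\varepsilon}<\infty$ for small $\varepsilon>0$.*

(b) *Let $\Phi,\Psi$ be slice functions, and let $f,g$ be the polynomials of $v,w$. For every $f$, the function $\Phi(w)|\operatorname{Res}(f,g)|^{-1/2}$ is integrable in $w$. If $m=n$, its product with $\Psi(v)$ is integrable in $(v,w)$.*

*Proof.* (a) Write $N=\sum_\mu N_\mu$. By (2.3), $\mathbb EN_\mu\le q^{-|\mu|}\prod_{j\ne0}\eta_{m_j}^{-1}$. Hence
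$$\mathbb EN\le\prod_{j\ne0}\sum_{k\ge0}q^{-|j|k}/\eta_k=1+O(1/q).$$
Since $N_\mu\ll q^{m|\mu|}$, we have $\mathbb EN_\mu^{1+\varepsilon}\ll q^{-(1-m\varepsilon)|\mu|}$. Minkowski's inequality gives the second claim.

(b) By (a) and (2.2), the pushforward of $|\Phi|\,dw$ to $g$ has a compactly supported density in $L^{2+\varepsilon}$. By Hölder's inequality, it suffices that $|\operatorname{Res}|^{-s}$ be locally integrable for $s<1$.

For fixed $f$ this holds because the hyperplanes $g(\theta)=0$, for $\theta$ a root of $f$, cross normally. For the joint statement, scale $x$ so that $f,g$ are integral. The valuation of the resultant is the colength of the ideal $(f,g)\subset\mathcal O[x]$. By Lemma 2.1, it equals $k$ with probability at most $(k+1)^nq^k\cdot q^{-2k}$. ∎

### 2.4. Weil indices

Let $\gamma(M)$ be the Weil index of $\psi(\frac12M[y])$. It is a character of the Witt group. Facts (W1) and (W2) below are standard [We].

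**(W1)** The integral of $\psi(\frac12M[y])$ over a lattice has modulus at most $|\det M|^{-1/2}$. It equals $\gamma(M)|\det M|^{-1/2}$ for large lattices. If the integrand is trivial on a lattice $J$, then
$$\gamma(M)=[J^\perp:J]^{-1/2}\sum_{y\in J^\perp/J}\psi(\tfrac12M[y]).$$

**(W2)** If $M$ has even rank over an étale algebra, then $\gamma(\operatorname{tr}tM)=(t,d(M))\,\gamma(\operatorname{tr}M)$. In particular, $\Gamma(t)=\gamma(\operatorname{tr}\langle ct\rangle)$ satisfies $\Gamma(stu)\Gamma(u)=\Gamma(su)\Gamma(tu)(s,t)$.

**(W3)** The sum of $\gamma(\operatorname{tr}\langle t\rangle)$ over all square classes of an étale algebra is positive (compare [K]).

For (W3), we may work over a field with a character of conductor $\mathcal O$. If $\operatorname{val}t=-j\ll0$, the index of $\psi(ty^2)$ is $\int_{\mathcal O}\psi(ty^2)\,dy$ times a positive number depending only on $j$. Integrating this integral over such $t$ gives $q^{\lfloor j/2\rfloor}-q^{\lfloor(j-1)/2\rfloor}$. This is nonnegative, and is positive for even $j$.

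Let $v=(A,B)$ and $w=(A',B')$ have types $(f,\alpha)$ and $(g,\beta)$. Put
$$v*w=A\otimes B'-B\otimes A'.$$
This form is the transfer from $L_g$ of $\beta v(\theta_g)/g'(\theta_g)$. It is also the transfer from $L_f$ of $-\alpha w(\theta_f)/f'(\theta_f)$. Its determinant has absolute value $|\det A|^m|\det A'|^n|\operatorname{Res}(f,g)|$.

Let $\Gamma_g(\zeta)$ be the Weil index of $\psi\big(\operatorname{tr}(\zeta y^2/g'(\theta_g))\big)$. For $n$ odd and $m$ even,
$$\gamma(v*w)=(\delta,g(\theta_f))\;\Gamma_g\big(d(A)\beta f(\theta_g)/2\big).\tag{2.4}$$
Indeed, (W2) over $L_f$ reduces this to $\delta=1$. In that case the common isotropic subspace makes $v(\theta_g)$ Witt equivalent to $\langle d(A)f(\theta_g)\rangle$.

For a $\mathrm{GL}_m(\mathcal O)$-invariant slice function $\Phi$, put
$$\check\Phi(A,B)=\int\Phi(A',B')\,\psi\big(\tfrac12\operatorname{tr}(AB'-BA')\big)\,dA'dB'.$$
If $m\ge n$, then, whenever the sum converges absolutely,
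$$\int\Phi(w)\,\frac{\gamma(v*w)}{|\det v*w|^{1/2}}\,dw=\frac{\eta_m}{\eta_{m-n}}\sum_{\Lambda\subset K^n}\operatorname{vol}(\Lambda)^m\,\check\Phi(v|_\Lambda\oplus0).\tag{2.5}$$
Both sides equal $\int_{K^{m\times n}}\check\Phi(XvX^T)\,dX$. For the left side, use (W1), Lemma 2.2(b) and dominated convergence. For the right side, sort $X$ by its row lattice.

## 3. Four functions

A *state* is a pair $(f,\xi)$ with $f\in\mathcal O[x]$ and $\xi\in C_f$. There is one state $\emptyset$ of degree zero. Write $R_f=\mathcal O[\theta_f]$, and abbreviate the state $(f,g(\theta_f))$ to $(f;g)$. States whose polynomials are coprime modulo $\pi$ can be multiplied, using $R_{f_1f_2}=R_{f_1}\times R_{f_2}$.

For states of odd degree, put
$$a(f,\xi)=1_{\mathcal U}(N\xi)\,\ell_f^\sigma(\xi N\xi),\qquad \tilde a(f,\xi)=1_{\mathcal U}(N\xi)\,|\sigma|^{n-1}\widehat{\ell_f^\tau}(\xi).$$
Thus $a(f,\xi)$ counts the lattices on which a pencil of type $(f,\sigma\xi)$ is good and $\sigma$-even. Theorem 2 for monic integral $F$ says that $\tilde a=a$.

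For any state, let $b(g,\epsilon)$ count the lattices on which a pencil of type $(g,\sigma\epsilon)$ is $\sigma$-even with $A$ unimodular. Put
$$\tilde b(g,\zeta)=|C_g|^{-1/2}\sum_{\epsilon\in C_g}b(g,\epsilon)\,\Gamma_g(\epsilon\zeta).$$
By (W2), this transform is unitary. Call $g$ *admissible* if $b(g,\cdot)\ne0$. Put $d_\sigma g=|\sigma|^{-3m/2}dg$. All these definitions are invariant under $x\mapsto x+c$ for $c\in\mathcal O$.

Let $w\in(S_m^\sigma)^2$ be random, of type $(g,\sigma\epsilon)$, and let $v\in(S_n^\tau)^2$ be random with $n$ odd. Formula (2.2) gives
$$\mathbb E\big[1_{|\det A'|=1}\,\varphi(g,\epsilon)\big]=\eta_m|\tau/\sigma|^m\int e_g^{-1}\sum_\epsilon b\,\varphi\;dg,\tag{3.1}$$
$$\mathbb E\big[1_{\rm good}\,\varphi(f,\delta)\big]=\eta_n|\sigma|^{n-1}\int\frac2{e_f}\sum_{\delta\in H_f}\ell_f^\tau\,\varphi\;df.\tag{3.2}$$

**Lemma 3.1.**

1. *The functions $b,\tilde b$ are real, multiplicative and $R_g^\times$-invariant. In even degree they vanish unless the norm of the class lies in $\mathcal U$.*
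2. *If $g=h^2+\sigma^2h_1$, with $h,h_1\in\mathcal O[x]$, $h$ monic and $\deg h_1<2\deg h$, then $b(g,1)\ge1$.*
3. *If $g$ is admissible and coprime to $f$ modulo $\pi$, then $g(\theta_f)\in U_\sigma(R_f)$.*
4. *The functions $a,\tilde a$ are $U_\sigma(R_f)$-invariant. We have $a(f,1)\ge1$ and $\tilde a(f,1)\ge0$, and both equal 1 for linear $f$.*
5. *If $m$ is even and $\Sigma$ is a union of residue classes modulo $\pi$, then $0\le\int_\Sigma\tilde b(g,1)\,d_\sigma g\le\eta_m^{-1}$.*

*Proof.* (1) The order $R_g$ is self-dual for $\operatorname{tr}(yz/g'(\theta_g))$. Hence $b(g,\epsilon)$ counts the $R_g$-lattices $J$ with
$$\sigma\epsilon J=(R_g:J),\qquad \epsilon y^2\in R_g\ \text{ for all }y\in J.\tag{3.3}$$
This gives invariance and multiplicativity for $b$. They follow for $\tilde b$, since $(g_1g_2)'$ and $g_1'$ differ by a unit of $R_{g_1}$. Invariance under $-1$ gives reality.

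The support claim for $b$ follows from (E). For $\tilde b$, average over $u\in\mathcal O^\times$, using
$$\Gamma_g(u\zeta)=(u,N\zeta)\,\Gamma_g(\zeta)\qquad(u\in K^\times,\ m\text{ even}).\tag{3.4}$$

(2) Take $J=R_g+R_g\,h(\theta_g)/\sigma$. This is a ring with $\sigma J\subset R_g$, and all its squares lie in $R_g$. Its index over $R_g$ is $|\sigma|^{-m/2}$, so $A$ is unimodular on it.

(3) This is trivial if $\sigma$ is a unit. Otherwise apply (E) to $A'$ and $w(\theta_f)$, where $w$ is a good pencil with polynomial $g$.

(4) Multiplying the first $(n-1)/2$ vectors of the power basis by $\sigma^{-1}$ gives a lattice counted by $a(f,1)$. The other claims about $\xi=1$ are immediate.

Let $u=1+\sigma^2r\in R_f^\times$, and let $\Lambda$ be counted by $a(f,\xi)$. The coefficients of $\operatorname{adj}(v(x))A$ span $\sigma R_f$, so $\sigma r\Lambda\subset\Lambda$. Replacing $\xi$ by $u\xi$ therefore changes both Gram matrices by multiples of $\sigma$, and $\Lambda$ remains good. So $a$ is invariant.

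For $\tilde a$, we must show that $(\delta,u)=1$ whenever there is a $\tau$-even pencil $v$ of class $\delta$ with $d(v(x))=\tau f$. Choose $g=(f+1)^2+\sigma^2h_1$ with $\deg h_1<n$ and $h_1(\theta_f)=r$. Perturb $r$ slightly if needed to make $g$ separable. Then $g(\theta_f)=u$, so $f(\theta_g)$ is a unit. Let $w$ be the pencil on the lattice $J$ of (2).

By (E), $v(\theta_g)\cong M_0\perp\langle\tau u'\rangle$ with $u'\in f(\theta_g)U_\tau(R_g)$. The part of $v*w$ coming from $M_0$ is 2-even and unimodular, so it has Weil index 1. Thus $\gamma(v*w)=\Gamma_g(u')$.

By (W1), $\Gamma_g(u')$ is a sum over $y\in\tau^{-1}J/J$, and here $y^2\in\tau^{-2}R_g$. So it depends only on the unit $u'$ modulo $\tau^2R_g$. Hence $\gamma(v*w)=\Gamma_g(f(\theta_g))$, and (2.4) gives $(\delta,u)=1$.

(5) For good $w$, (W1) gives
$$\Gamma_g(\epsilon)=|\tau|^{m/2}\sum_{y\in\tau^{-1}\mathcal O^m/\mathcal O^m}\psi(A'[y]/\sigma).$$
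Averaging the diagonal of $A'$ over its class modulo $\pi\sigma$ kills every nonzero $y$. By (3.1), the integral equals $\eta_m^{-1}\Pr(w\text{ good},\ g\in\Sigma)$. ∎

## 4. Limit formulas

Define positive operators on functions of states by
$$\Pi_mG(f,\xi)=\frac{e_f}{|\tau|^{n}}\int_{\deg g=m}\ \Pr_{u\in U_\sigma(R_f)}\big[g(\theta_f)\sim u\xi\big]\,\frac{G(g;f)}{|\operatorname{Res}|^{1/2}}\,d_\sigma g,$$
$$\Pi_n^*G(g,\zeta)=\frac{e_g}{|2\tau|^{m/2}}\int_{\deg f=n}\ \Pr_{u\in R_g^\times}\big[f(\theta_g)\sim u\zeta\big]\,\frac{G(f;g)}{|\operatorname{Res}|^{1/2}}\,df .$$
Here $g$ is always admissible.

**Proposition 4.1.** *At each state of odd degree, as $m\to\infty$ through even values,*
$$\Pi_mb\to Ia,\qquad \Pi_m\tilde b\to I\tilde a.$$
*At each admissible state of even degree, as $n\to\infty$ through odd values,*
$$\Pi_n^*a\to Ib,\qquad \Pi_n^*\tilde a\to I\tilde b.$$

The integrals converge absolutely by Lemma 2.2(b). It suffices to prove the formulas with $U_\sigma(\mathcal O)$ and $\mathcal O^\times$ in place of $U_\sigma(R_f)$ and $R_g^\times$, since we can then average using Lemma 3.1. We may assume that the class has norm in $\mathcal U$, since otherwise both sides vanish.

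### 4.1. The formulas for $\tilde a$ and $\tilde b$

Let $v$ have odd size, class $\delta$, and $d(v(x))=\tau f$. In (2.5), let $\Phi$ be the uniform probability density on good $\sigma$-even pencils. Then $\check\Phi(A,B)=1_{S_m^\tau}(A)\chi_m(B)$, where $\chi_m$ is a function on $\pi^{-1}S_m^\tau/S_m^\tau$ with $\chi_m(0)=1$. By Parseval, $\sum|\chi_m|^2=1/p_m$.

A nonzero class $B_0\oplus0$ with $B_0$ of size $n$ has at least $\lfloor m/n\rfloor$ conjugates under permutation matrices. Hence $\chi_m(B_0\oplus0)\to0$. By (E), only lattices of volume at most one occur. By (F), the right side of (2.5) tends to $\ell_f^\tau(\delta)$.

Evaluating the left side by (2.4), (3.1) and $|C_g|^{1/2}=e_g|2|^{-m/2}$, we get
$$I\,\ell_f^\tau(\delta)=\lim_m\int(\delta,g(\theta_f))\,\tilde b(g;f)\,|\operatorname{Res}|^{-1/2}\,d_\sigma g.$$
Multiply by $2e_f^{-1}|\sigma|^{n-1}(\delta,\xi)$ and sum over $H_f$, which has order $e_f^2|2|^{1-n}/4$. The Hilbert symbol is replaced by $\frac12e_f|\tau|^{1-n}$ times the indicator of $g(\theta_f)\in\xi K^\times L_f^{\times2}$.

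If $\tilde b(g;f)\ne0$, then $Ng(\theta_f)=Nf(\theta_g)\in\mathcal U$. So $K^\times$ may be replaced by $U_\sigma(\mathcal O)$, which contains $2/|\tau|$ square classes. This gives $\Pi_m\tilde b\to I\tilde a$.

Now fix $w$ of even size and type $(g,\sigma\epsilon)$, with $N\epsilon\in\mathcal U$ and $|\det A'|=1$. Apply the same argument, averaging over good $\tau$-even $v$. The unit $d(A)/\tau$ has uniformly distributed square class, independent of $(f,\delta)$. So (2.4) and (3.2) give
$$I\,b(g,\epsilon)=\lim_n|\tau|^{-m/2}\int\tilde a(f;g)\;\mathbb E_{u\in\mathcal O^\times}\Gamma_g\big(u\epsilon f(\theta_g)\big)\,|\operatorname{Res}|^{-1/2}\,df.$$
By (3.4), the average vanishes unless $N\epsilon\cdot\operatorname{Res}\in\mathcal U$. This justifies the cutoff in $\tilde a$, and shows that the formula also holds for $N\epsilon\notin\mathcal U$.

Apply the transform defining $\tilde b$, using
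$$\sum_\epsilon\Gamma_g(\epsilon\zeta)\Gamma_g(\epsilon\zeta')=|C_g|\,1_{\zeta'\sim-\zeta}.$$
This gives $\Pi_n^*\tilde a\to I\tilde b$.

### 4.2. The formulas for $a$ and $b$

Let $v$ have type $(f,\alpha)$ and size $n$ of either parity. Assume $|\det A|=|\sigma|$ if $n$ is odd, and $|\det A|=1$ if $n$ is even. Put $m=n+2r+1$.

Let $\mathsf C$ be the $r\times(r+1)$ matrix with rows $xe_i-e_{i+1}$. Its kernel is spanned by $\kappa=(1,x,\dots,x^r)^T$. Consider the affine space $\mathcal W$ of pencils
$$w(x)=\begin{pmatrix}0&0&\mathsf C\\0&v(x)&E_1\\ \mathsf C^T&E_1^T&E_2\end{pmatrix}.$$
With $y=E_1\kappa\in\mathcal P_{r+1}^n$ and $h=E_2[\kappa]\in\mathcal P_{2r+1}$, we have
$$\det w(x)=(-1)^r\big(h\det v(x)-\operatorname{adj}v(x)[y]\big).\tag{4.1}$$
Deleting the first row and column of the last block leaves the determinant $(-1)^r\det v(x)$. By (2.1), the type $(g,\beta)$ of $w$ therefore satisfies
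$$\alpha\sim(-1)^mc\,g(\theta_f),\qquad \beta\sim(-1)^nc\,f(\theta_g),\qquad c=d(A)d(A').\tag{4.2}$$

The block unipotent group $\mathcal N$ acts on $\mathcal W$. Let $O(w)$ count the volume-one lattices on which $w$ is good and $\sigma$-even. We compute $\int_{\mathcal N\backslash\mathcal W}O(w)$ in two ways.

*First computation.* Two blocks of $\mathcal N$ translate $E_1$ by $Z_1\mathsf C$ and $E_2$ by $Z_2\mathsf C+(Z_2\mathsf C)^T$. Over $\mathbb Z$, these translations are exactly the kernels of the surjections $E_1\mapsto y$ and $\frac12E_2[\cdot]\mapsto h/2$. For the second map, this is because the relations $xt_it_j=t_{i+1}t_j$ identify all monomials with the same image. The powers of 2 cancel, so the quotient measure is $dy\,dh$.

The third block translates $y$ by $v(x)\mathcal P_r^n$. We can thus make $y\in K^n$ in exactly one way, and the measure becomes $|\det A|^{r+1}dy\,dh$.

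Put $G=d(w(x))$. By (2.1) and (4.1), the map $(y,h)\mapsto G$ is $e_f$-to-one onto the set of polynomials satisfying the first relation in (4.2). Its Jacobian has absolute value
$$|2|^n|\det A|^{2r+2+(n-1)/2}|NG(\theta_f)|^{1/2}.$$
So the integral equals the following integral over that set:
$$e_f|2|^{-n}|\det A|^{-m/2}\int O(w)\,|NG(\theta_f)|^{-1/2}\,dG.\tag{4.3}$$

*Second computation.* Each lattice is an $\mathcal N$-translate of a unique block lattice $\Lambda_1\oplus\Lambda_2\oplus\Lambda_3$. Put $\lambda_i=\operatorname{vol}\Lambda_i$, so that $\lambda_1\lambda_2\lambda_3=1$. We need $v$ to be $\sigma$-even on $\Lambda_2$, and $\mathsf C$ to be integral on $\Lambda_1\times\Lambda_3$.

Divide the volume of the allowed $(E_1,E_2)$ by the volume of the stabilizer of the lattice in $\mathcal N$. The result is
$$\frac{|\sigma|^{2r+2}\lambda_2^{-2r-2}\lambda_3^{-2n-2r-4}}{\lambda_1^{n+r+1}\lambda_2\lambda_3^{-n-r}}=|\sigma|^{2r+2}\lambda_2^{n-r-2}\lambda_3^{-3}.$$
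This must be multiplied by the probability of goodness.

Write (4.1) for the leading coefficients, in bases of the $\Lambda_i$. It shows that goodness forces the leading coefficient of $\mathsf C$ to have full rank modulo $\pi$. If that holds and $\lambda_2=1$, the probability is $1-q^{-1}$. Indeed, the analogue of $h$ is uniform in $\sigma\mathcal O$, which settles the cases where $n$ is even or $\sigma$ is a unit. In the remaining case, $\operatorname{adj}A$ has rank one modulo $\pi$ and $y$ is uniform.

Write $(\Lambda_1,\Lambda_3)=(t\Lambda_1^0,t^{-1}\Lambda_3^0)$ with $|t|=\lambda_2$. Identify the first space with $\mathcal P_{r-1}$ and the dual of the third with $\mathcal P_r$. The conditions on $\mathsf C$ say exactly that $M=(\Lambda_3^0)^\vee$ is a lattice as in Lemma 2.1 and that $\Lambda_1^0=M\cap\mathcal P_{r-1}$. The weight becomes $|\sigma|^{2r+2}\lambda_2^m\operatorname{vol}(M)^3$, and
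$$\sum_M\operatorname{vol}(M)^3=\sum_{t_0\ge\dots\ge t_r=0}q^{-2\sum t_i}=\prod_{i=1}^r(1-q^{-2i})^{-1}\longrightarrow I.$$
By (F), the terms with $\lambda_2<1$ are negligible. Hence (4.3) equals
$$|\sigma|^{m-n+1}(1-q^{-1})\big(I\cdot\#\{\Lambda_2:\ v|_{\Lambda_2}\text{ good}\}+o(1)\big).\tag{4.4}$$

If $n$ is odd, write $G=ug$ with $u\in\mathcal O^\times$. Then $dG=du\,dg$. By (4.2), $O(w)=b(g;f)$, and only $u\in U_\sigma(\mathcal O)$ contributes. That group has volume $(1-q^{-1})|\sigma|$, and we get $\Pi_mb\to Ia$.

If $n$ is even, write $G=\sigma ug$. Then $dG=|\sigma|^{m+1}du\,dg$ and $|NG(\theta_f)|=|\sigma|^n|\operatorname{Res}|$. By (4.2), $O(w)=a(g;f)$. We get $\Pi_m^*a\to Ib$. This proves Proposition 4.1. ∎

## 5. Monic forms over a large residue field

In this section, $q$ exceeds a suitable absolute constant. Applying $\phi\mapsto\widehat\phi$ twice multiplies by $|2|^{1-n}$, so Theorem 2 is symmetric in $\sigma,\tau$. If $p=2$, we may therefore assume that $\sigma$ is not a unit. Admissible polynomials then have even degree.

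Suppose instead that $p$ is odd. Then $\Pi_m=\Pi_m^*$, and $a=b$ in odd degree. Also $\Gamma_g=1$ on the support of $b$, which contains $(g,1)$. So $\tilde b(g,1)\ge0$, and (W2) gives $\tilde a=\tilde b$ on the support of $b$ in odd degree.

Moreover, for odd $p$, $b(g;f)>0$ implies $b(f;g)>0$. Indeed, $R_{fg}\subset L_f\oplus L_g$ is self-dual for $\operatorname{tr}(yz/(fg)')$. If $J\subset L_g$ is a self-dual $R_g$-lattice, then the projection of $R_{fg}\cap(L_f\oplus J)$ is a self-dual $R_f$-lattice. Thus Proposition 4.1 gives, as $n\to\infty$ with $n\not\equiv\deg u\pmod 2$,
$$\Pi_n^*b(u)\to Ib(u),\qquad\text{and}\qquad\Pi_n^*\tilde b(u)\to I\tilde b(u)\ \text{ if }b(u)>0\qquad(p\text{ odd}).\tag{5.1}$$

### 5.1. Localization

For $S\subset\mathbb F_q$, a polynomial or state is *at* $S$ if all roots of its reduction lie in $S$, and *off* $S$ if none do. Factorization into these two parts preserves measure. Let $\Pi_m^S$ and $\Pi_n^{S*}$ be the operators with integration restricted to polynomials at $S$. Dropping the subscript means summing over all degrees. For $S=\{0\}$ we write the superscript $0$.

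Let $X$ be the set of states at $\{0\}$, with measure $|\tau|^ne_f^{-1}df$ on each class. Let $Y$ be the set of admissible states at $\{0\}$, with measure $|\tau/\sigma|^me_g^{-1}dg$ on each class. Let $Y^+\subset Y$ be the support of $b$.

On functions with the invariances of Lemma 3.1, the operators $\Pi^0$ and $\Pi^{0*}$ are adjoint. Indeed, both pairings equal
$$\iint G_1(g;f)\,G_2(f;g)\,|\operatorname{Res}|^{-1/2}\,df\,d_\sigma g.$$

**Lemma 5.1.** $\|\tilde b\|_Y^2=\|b\|_Y^2<2$.

*Proof.* Let $N_m$, $N_m^0$ and $N_m'$ be the squared norms of $b$ on the states of degree $m$ that are unrestricted, at $\{0\}$, and off $\{0\}$. Multiplicativity gives $N_m=\sum_jN_j^0N'_{m-j}$. By (3.1) and Lemma 2.2(a), $N_m\le1+O(1/q)$.

Since $b^2\ge b$, we have $N'_m\ge\Pr(A',B'\text{ unimodular})=1-O(1/q)$ in every admissible degree. Hence $\sum_jN_j^0\le1+O(1/q)$. ∎

**Proposition 5.2.** *There are constants $\Theta,\tilde\Theta$ such that*
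$$\Pi^{0*}\Pi^0b=\Theta b\ \text{ on }Y,\qquad \Pi^{0*}\Pi^0\tilde b=\tilde\Theta\tilde b\ \text{ almost everywhere on }Y^+.$$

*Proof.* We run one argument twice: first with $\mathsf B=b$, and then with $\mathsf B=\tilde b$. If $p=2$, let $\mathsf A$ be $a$ or $\tilde a$ accordingly. If $p$ is odd, let $\mathsf A=\mathsf B$.

In the first run, put $\Omega=Y$. Its conclusion gives
$$\langle\Pi^{0*}\Pi^0|\tilde b|,b\rangle=\Theta\langle|\tilde b|,b\rangle<\infty.$$
For odd $p$ it will also show that $\Pi^0b$ is a multiple of $b$, so that $\langle\Pi^0|\tilde b|,b\rangle<\infty$. In the second run, let $\Omega\subset Y^+$ be the set of full measure on which these transforms of $|\tilde b|$ are finite. It contains the atom $\emptyset$. By translation invariance, $\Pi^0|\tilde b|$ is then finite at the states $s_0=\emptyset$ and $s_1=(x,1)$.

Put $S=\{0,1\}$.

*Step 1: factorization of $\mathsf A$.* For $s$ at $S$ and $s'$ off $S$, we show that
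$$\mathsf A(ss')=\mathsf A^\circ(s)\,\beta(s').\tag{5.2}$$
For odd $p$ this holds with $\mathsf A^\circ=\beta=\mathsf B$. For $p=2$, put $\mathsf A^\circ=\Pi^S\mathsf B$, defined where it converges absolutely. Parts (1) and (3) of Lemma 3.1 give
$$\Pi_m\mathsf B(ss')=\sum_j\Pi_j^S\mathsf B(s)\,\nu_{m-j}(s'),\tag{5.3}$$
where $\nu_m(s')$ is the part of $\Pi_m\mathsf B(s')$ coming from $g$ off $S$.

Consider $\mathsf B=b$. The polynomials in Lemma 3.1(2) have $d_\sigma g$-measure one in each even degree, with $\bar h$ uniformly distributed. So $\nu_m(s')\ge1-3/q$ for even $m$ when $s'$ is $\emptyset$ or $(x-c,1)$. By (5.3) and Proposition 4.1, $\mathsf A^\circ$ is finite everywhere. Its term of degree zero shows that $\mathsf A^\circ(s_0),\mathsf A^\circ(s_1)>0$.

Consider $\mathsf B=\tilde b$. Lemma 3.1(5) shows that $\mathsf A^\circ(s_0)\ge1$, and that $\nu_m(\emptyset)$ is nonnegative and bounded. Take a Banach limit over even $m$ in (5.3), with $s=s_1$ and $s'=\emptyset$. The left side gives $I$, so $\mathsf A^\circ(s_1)>0$.

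In either run, let $\deg ss'$ be odd and $i\equiv\deg s\pmod2$. By (5.3),
$$\sum_j\Pi_j^S\mathsf B(s_i)\,\Pi_{m-j}\mathsf B(ss')=\sum_j\Pi_j^S\mathsf B(s)\,\Pi_{m-j}\mathsf B(s_is').$$
Letting $m\to\infty$ proves (5.2), with $\beta(s')=\mathsf A(s_is')/\mathsf A^\circ(s_i)$.

For every $p$, we now have $\beta(f,1)\ge0$ and $\mathsf A^\circ(f,1)\ge0$. For $p=2$ this follows from Lemma 3.1(4) and (5.2), because $\beta$ is positive at $\emptyset$ and at $(x-c,1)$. In the first run, $\beta(f,1)$ is bounded below by a positive constant.

*Step 2: the eigenvalue equation.* Put $\beta_n=\int\beta(f,1)\,df$, integrating over $f$ off $S$ of degree $n$. Let $u=u_0u_1$, where $u_0\in\Omega$ and $u_1$ is the translate to $\{1\}$ of an element of $\Omega$. For $n\not\equiv\deg u\pmod 2$, formula (5.2) and Lemma 3.1 give
$$\Pi_n^*\mathsf A(u)=\sum_j\Pi_j^{S*}\mathsf A^\circ(u)\,\beta_{n-j}.$$
The left side tends to $I\,\mathsf B(u)$, by Proposition 4.1 or (5.1).

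For $u=\emptyset$ all terms are nonnegative, and the terms $j=0,1$ show that $(\beta_n)$ is bounded. The series $\sum_j\Pi_j^{S*}\mathsf A^\circ(u)$ converges absolutely. In the first run this follows from the lower bound on $\beta_n$, and in the second from the definition of $\Omega$.

Let $\beta^{\rm ev},\beta^{\rm odd}\ge0$ be Banach limits of the even and odd subsequences of $(\beta_n)$. Put $c_\pm=(\beta^{\rm odd}\pm\beta^{\rm ev})/2$. Let $\mathsf Z=\Pi^0\mathsf B$ if $p=2$, and $\mathsf Z=\mathsf B$ otherwise. On $\Omega$, define
$$G_\pm(u)=\sum_j(\pm1)^{j+\deg u}\,\Pi_j^{0*}\mathsf Z(u).$$
Taking Banach limits and factoring over the two points of $S$, we obtain
$$I\,\mathsf B\otimes\mathsf B=c_+\,G_+\otimes G_++c_-\,G_-\otimes G_-\qquad\text{on }\Omega\times\Omega.$$
The left side has rank one and $c_+\ge|c_-|$, so $c_+>0$. Hence either $c_-=0$ or $G_+,G_-$ are linearly dependent. In both cases $G_+$ is a multiple of $\mathsf B$.

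For $p=2$ this is the assertion. For odd $p$ we apply it twice, which is allowed because $b(g;f)>0$ implies $b(f;g)>0$. ∎

### 5.2. The Perron–Frobenius argument

**Proposition 5.3.** *We have $\tilde b=b$ and $\tilde a=a$.*

*Proof.* Both $b$ and $\tilde b$ equal 1 on the atom $\emptyset$, which has mass one. By Lemma 5.1 and Cauchy–Schwarz, $\langle\tilde b,b\rangle\ge2-\|b\|^2>0$. Adjointness therefore gives $\tilde\Theta=\Theta$.

We can write
$$\langle\Pi^0G_1,\Pi^0G_2\rangle_X=\int G_1(g_1;f)\,G_2(g_2;f)\,d\omega(f,g_1,g_2).$$
The measure $\omega$ is symmetric in $g_1,g_2$. Its density is positive exactly when
$$g_1(\theta_f)/g_2(\theta_f)\in U_\sigma(R_f)L_f^{\times2}.\tag{5.4}$$
Taking $G_1=1_{Y\setminus Y^+}$ and $G_2=b$ shows that $\omega$ does not connect $Y^+$ with its complement.

Put $\rho=\tilde b/b$ on $Y^+$. Then
$$\int\big(\rho(g_1;f)-\rho(g_2;f)\big)^2\,b(g_1;f)\,b(g_2;f)\,d\omega=2(\Theta-\tilde\Theta)\,\|\tilde b\,1_{Y^+}\|^2=0.$$
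The two square terms are finite and dominate the cross term. By local constancy, $\rho(g_1;f)=\rho(g_2;f)$ whenever both states lie in $Y^+$ and (5.4) holds.

For a good pencil $w$ of even size and type $(g,\sigma\epsilon)$, let $\rho(w)$ be the value of $\rho$ on the factor of $(g,\epsilon)$ at $\{0\}$. Every element of $Y^+$ arises this way; if its degree is odd, first multiply it by $(x-1,1)$.

Suppose that good pencils $w_1,w_2$ each arise from a good pencil $v$ of odd size by adding or deleting one row and column, in some basis. Suppose also that the three polynomials are separable, with $g_1,g_2$ coprime to $f$. Then (4.2) with $r=0$, together with Lemma 3.1(3), gives (5.4) for the factors at $\{0\}$. Hence $\rho(w_1)=\rho(w_2)$.

Given $w$, put $v(x)=w(x)\perp\langle\sigma x\rangle$. There is a basis in which all leading blocks of $v$ are good. For odd $p$, diagonalize $A$. For $p=2$, split the leading form of $w$ into binary blocks. Then add the last basis vector, where necessary, to the first vector of each block, so that this vector has length in $\sigma\mathcal O^\times$.

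A small perturbation of $B$ secures separability and coprimality without changing $\rho(w)$. Descending through the leading blocks gives $\rho(w)=\rho(\emptyset)=1$. Thus $\tilde b=b$ on $Y^+$. Since $\tilde b(g,\cdot)$ and $b(g,\cdot)$ have the same norm, they agree on all of $Y$.

Now suppose that $\bar g$ is a power of any irreducible polynomial. Then $R_g\cong\mathcal O'[x]/(g_1)$, with $\mathcal O'/\mathcal O$ unramified and $g_1$ at $\{0\}$. Description (3.3) depends only on the ring. The trace functionals defining $\Gamma_g$ and $\Gamma_{g_1}$ differ by a unit of that ring. So the result over $\mathcal O'$ gives $\tilde b(g,\cdot)=b(g,\cdot)$.

Multiplicativity gives $\tilde b=b$ everywhere. Proposition 4.1 then gives $\tilde a=a$. ∎

## 6. All forms over a large residue field

Now $n$ is odd, and $\sigma,\tau$ are arbitrary. Put $e=\operatorname{val}2$, and assume that $q$ is large in terms of $n$ and $e$.

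### 6.1. An uncertainty principle

Let $\mathcal F$ be the unitary Fourier transform on symmetric matrices, for the pairing $\psi(\frac12\operatorname{tr}XY)$.

**Lemma 6.1.** *Let $\phi\in L^2(\mathrm{Sym}_n(K))$ be supported on $\det X\in\pi\sigma\mathcal O$. If $\mathcal F\phi$ is supported on $\det Y\in\tau\mathcal O$, then $\phi=0$.*

*Proof.* Let $E_j$ be multiplication by the indicator of $\operatorname{val}\det=j$. Say that a size has *level* $l$ if $\mathcal F$ is within $o(1)$ in norm, as $q\to\infty$, of an operator $\mathcal F^\flat$ with $E_i\mathcal F^\flat E_j=0$ for $i+j>l$. It suffices to show that odd sizes have level $e$, since then
$$\|\phi\|^2=\langle(\mathcal F-\mathcal F^\flat)\phi,\mathcal F\phi\rangle=o(1)\|\phi\|^2.$$

*Size one has level $e$.* For $i+j=e+k$, the Hilbert–Schmidt norm of $E_i\mathcal FE_j$ is at most $q^{-k/2}$. For fixed $k$ these blocks form an orthogonal direct sum. Now sum over $k\ge1$.

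*Levels add.* For a decomposition into two blocks, write $\mathcal F=\mathcal F_{11}\mathcal F_{12}\mathcal F_{22}$ as a product of partial transforms. The ratio $\det X/\det X_{11}$ is the determinant of a translate of $X_{22}$. Likewise $\det Y/\det Y_{22}$ is the determinant of a translate of $Y_{11}$. Translation changes a Fourier transform only by a phase.

So, up to $o(1)$, the transforms $\mathcal F_{22}$ and $\mathcal F_{11}$ impose
$$\operatorname{val}\frac{\det X\det Y_{22}}{\det X_{11}}\le l_2,\qquad \operatorname{val}\frac{\det X_{11}\det Y}{\det Y_{22}}\le l_1.$$
The transform $\mathcal F_{12}$ leaves $X_{11}$ and $Y_{22}$ fixed. Adding the inequalities gives level $l_1+l_2$.

*Size two has level $0$.* It has level $2e$, so assume $e\ge1$. Fix $i+j=1$, and put $P=\sum_{k\ge j}E_k$ and $P'=\mathcal F^{-1}\big(\sum_{k\ge i}E_k\big)\mathcal F$. It suffices to show that $\|PP'\|=o(1)$ uniformly, since we can then remove the $2e$ remaining antidiagonals.

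Let $Q$ be the ternary form $\det$, and let $\mathbf n(s)$ be multiplication by $\psi(sQ)$. Put $\bar{\mathbf n}(t)=\mathcal F^{-1}\mathbf n(t)\mathcal F$. This operator has kernel
$$C\,\gamma_t\,|t|^{-3/2}\,\psi\big(-Q(X-X')/4t\big),$$
where $\gamma_t$ is the Weil index of $\psi(tQ)$. The projections $P,P'$ are the averages of $\mathbf n(s)$ and $\bar{\mathbf n}(t)$ over $s\in\pi^{-j}\mathcal O$ and $t\in\pi^{-i}\mathcal O$.

The element $u=1-4st$ is a unit. Put $\mathbf h_u\phi(X)=\phi(X/u)$. Comparing kernels gives
$$\bar{\mathbf n}(t)\,\mathbf n(s)=(\gamma_t/\gamma_{t/u})\;\mathbf n(s/u)\,\mathbf h_u\,\bar{\mathbf n}(t/u).$$
Hence $PP'PP'=\mathbb E_{s,t}\,(\gamma_t/\gamma_{t/u})\,P\mathbf h_uP'$.

For a unit $z$, the substitution $(s,t)\mapsto(s/z,zt)$ fixes $u$ and, by (W2), multiplies the scalar by $(z,u)$. If $\operatorname{val}(st)=-1$, then $\operatorname{val}(u-1)=2e-1$, so $K(\sqrt u)$ is ramified. These terms therefore cancel. The remaining pairs have probability at most $2/q$. So $\|PP'\|^3=\|PP'PP'\|\le2/q$.

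Finally, write $n=2+\dots+2+1$. ∎

### 6.2. A commutation relation

Let $\mathcal H$ be the $L^2$-space of pairs $(f,\delta)$, with $f\in K[x]$ of degree $n$ and $\delta\in H_f$, for the measure $2e_f^{-1}df$ on each class. The operator $\mathcal T\phi=|2|^{(n-1)/2}\widehat\phi$ is a unitary involution of $\mathcal H$.

Below, *invariant* means invariant under $\mathrm{GL}_n(\mathcal O)$ and under scaling by units. For an invariant slice function $\Phi$ on $\operatorname{val}\det A=j$, let $\Phi^\natural$ be the density of the pushforward of $\Phi\,dv$ to $(f,\delta)$. By (2.2), for $v$ on that slice,
$$\Phi^\natural(f,\delta)=C\,q^{-j(n+1)}\sum_{\operatorname{vol}\Lambda=1}\Phi(v|_\Lambda),\tag{6.1}$$
with $C>0$ independent of $j$.

If $\Phi=\varphi_1(A)\varphi_2(B)$ with both factors invariant, then
$$\|(\varphi_1\otimes\varphi_2)^\natural\|_{\mathcal H}\le C(\varphi_1)\,\|\varphi_2\|_2.\tag{6.2}$$
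Indeed, by (6.1), the squared norm is a multiple of $\int_{\mathrm{SL}_n(K)}\langle h\varphi_1,\varphi_1\rangle\langle h\varphi_2,\varphi_2\rangle\,dh$. By (2.3), matrix coefficients of Schwartz functions in $L^2(\mathrm{Sym}_n(K))$ are $O(q^{-(\Delta(\mu)+|\mu|)/2})$, and hence square integrable.

For a unitary representation with a dense set of such vectors, [CHH] gives $|\langle h\varphi,\varphi\rangle|\le\Xi(h)\|\varphi\|^2$ for every $\mathrm{SL}_n(\mathcal O)$-fixed $\varphi$. Harish-Chandra's function satisfies $\Xi\ll(1+|\mu|)^Cq^{-\Delta(\mu)/2}$. Summing over $\mu$ proves (6.2).

Let $\mathcal E_{j,i}$ be the set of products $\varphi_1\otimes\varphi_2$ of invariant Schwartz functions, with $\varphi_1$ supported on $\operatorname{val}\det=j$ and $\mathcal F\varphi_2$ supported on $\operatorname{val}\det=i$.

**Lemma 6.2.** *If $\Phi\in\mathcal E_{j,i}$, $\Psi\in\mathcal E_{j',i'}$ and $i+j\ne i'+j'$, then $\langle\mathcal T\Phi^\natural,\Psi^\natural\rangle=0$.*

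*Proof.* For a form $M$ of odd rank, put $c(M)=\gamma(M)/\gamma(\langle d(M)\rangle)=\pm1$. This depends only on the Witt class and is unchanged by scaling. Let $\mathcal Q$ be the operator with symmetric kernel $c(v*w)|\operatorname{Res}(f,g)|^{-1/2}$, where $v,w$ represent $(f,\delta)$ and $(g,\epsilon)$.

*The kernel commutes with $\mathcal T$.* Let $c_f(\xi)$ be the value of $c$ on $\operatorname{tr}(\xi yz/f'(\theta_f))$. We abbreviate $g(\theta_f)$ to $g$, and $f(\theta_g)$ to $f$.

The common isotropic subspace gives $c(v*w)=c_g(\epsilon f)$ when $\delta=1$. By symmetry, $\varsigma:=c_g(f)=c_f(g)$. By (W2) over $L_f$, the ratio $c(v*w)/c_f(\delta g)$ does not depend on $\delta$. Hence
$$c(v*w)=\varsigma\,c_f(\delta g)\,c_g(\epsilon f).$$
The function $\delta\mapsto\varsigma c_f(\delta g)$ is a quadratic refinement of the Hilbert symbol on $H_f$. So $\sum_\delta c_f(\delta g)=\pm|H_f|^{1/2}$. The sign is positive by (W3), because
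$$\sum_{t\in C_f}\gamma(\operatorname{tr}\langle t\rangle)=\sum_{t\in K^\times/K^{\times2}}\gamma(\langle t\rangle)\cdot\sum_{\delta\in H_f}c_f(\delta g).$$
Completing the square shows that $\mathcal T$ multiplies $\delta\mapsto c_f(\delta g)$ by $\varsigma$. The same holds in the variable $\epsilon$, which proves the claim.

*The operator $\mathcal Q^2$ is scalar on $\mathcal E_{j,i}$.* Note that $\check\Phi\in\mathcal E_{i,j}$. Apply (2.5) with $m=n$ to two representatives of $(f,\delta)$, with $\operatorname{val}\det A=i$ and $i+1$. In the first case, only lattices of volume one contribute to the right side. In the second case the right side vanishes, by parity.

On the left, averaging over unit multiples of $w$ replaces $\gamma(v*w)$ by $\bar\gamma_k\,c(v*w)$. Here $k$ is the parity of $\operatorname{val}\det(v*w)$, and $\bar\gamma_k$ is the average of $\gamma(\langle t\rangle)$ over the square classes of that parity. By (W3), $\bar\gamma_0+\bar\gamma_1>0$. Normalize the two identities and add them. By (6.1),
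$$\mathcal Q\Phi^\natural=C_1\,q^{\,i(n+1)-n(i+j)/2}\,\check\Phi^\natural,\qquad\text{so}\qquad \mathcal Q^2\Phi^\natural=C_2\,q^{\,i+j}\,\Phi^\natural.$$
The nonzero constants $C_1,C_2$ do not depend on $i,j$.

Lemma 2.2(b) justifies Fubini's theorem. Applying it twice gives $\langle\mathcal T\mathcal Q^2\Phi^\natural,\Psi^\natural\rangle=\langle\mathcal T\Phi^\natural,\mathcal Q^2\Psi^\natural\rangle$, and the lemma follows. ∎

### 6.3. Theorem 2 for large $q$

For a pencil $v$ of class $\delta$ with $d(v(x))=\sigma F$, put
$$D(v)=|\sigma|^{n-1}\widehat{\ell_F^\tau}(\delta)-\ell_F^\sigma(\delta).$$
By (E), both terms vanish unless $F$ is integral. By Proposition 5.3, $D$ vanishes if $F$ is integral with unit leading coefficient. Interchanging the variables of $F$, we conclude that
$$D(A,B)=0\quad\text{unless }\det B\in\pi\sigma\mathcal O.\tag{6.3}$$

Fix a slice $\operatorname{val}\det A=j$, and put $j'=j+\operatorname{val}(\tau/\sigma)$. Let $1^\sigma$ be the indicator of $S_n^\sigma$, and let $1_j^\sigma$ be its restriction to $\operatorname{val}\det=j$. On the slice, $\ell^\sigma$ and $\ell^\tau$ are multiples of $(1_j^\sigma\otimes1^\sigma)^\natural$ and $(1_{j'}^\tau\otimes1^\tau)^\natural$. So $D\in\mathcal H$. By (6.2), the invariant function
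$$\phi(B)=\int1_j^\sigma(A)\,D(A,B)\,dA$$
lies in $L^2$.

Let $\Psi=1_j^\sigma\otimes\varphi\in\mathcal E_{j,i}$ with $i<\operatorname{val}\tau$. We show that $\Psi^\natural$ is orthogonal to both terms of $D$.

* For each volume-one lattice $\Lambda$, the integral of $\varphi$ over the forms that are $\sigma$-even on $\Lambda$ is zero. This is because the dual lattice of forms has determinants in $\tau\mathcal O$. Hence $\langle\ell^\sigma,\Psi^\natural\rangle=0$.
* The function $\mathcal F1^\tau$ is a multiple of $1^\sigma$. Decompose it by the valuation $i'\ge\operatorname{val}\sigma$ of the determinant. By (6.2), $\ell^\tau$ is a convergent sum of pushforwards from the sets $\mathcal E_{j',i'}$. Since $j'+i'\ge j+\operatorname{val}\tau>j+i$, Lemma 6.2 gives $\langle\mathcal T\ell^\tau,\Psi^\natural\rangle=0$.

Thus $\mathcal F\phi$ is supported on $\det\in\tau\mathcal O$. By (6.3) and Lemma 6.1, $\phi=0$. Integrating over $S_n^\sigma$ gives $\langle D,\ell^\sigma\rangle=0$.

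Interchanging $\sigma$ and $\tau$ replaces $D$ by a nonzero multiple of $\mathcal TD$. Hence $\langle D,\mathcal T\ell^\tau\rangle=0$ as well. Since $D$ is a linear combination of $\ell^\sigma$ and $\mathcal T\ell^\tau$, we get $\|D\|^2=0$. By local constancy, $D=0$.

Every $F$ is $\mathrm{GL}_2(\mathcal O)$-equivalent to a form with nonzero leading coefficient. So Theorem 2 holds for large $q$.

## 7. Small residue fields

Let $K_r/K$ be the unramified extension of degree $r$, with integers $\mathcal O_r$. Call a function of $r\ge1$ *exponential* if it is a finite sum $\sum c_iz_i^r$ with $z_i\ne0$. An exponential function that vanishes for large $r$ vanishes identically.

Let $Z$ be an affine $\mathcal O$-scheme of finite type whose generic fibre is smooth and carries a nowhere vanishing top form. Consider the subset of $Z(\mathcal O_r)$ cut out by finitely many fixed polynomial congruences. Its volume is exponential in $r$, for the following reasons.

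* Néron smoothening [BLR, §3.1] replaces $Z$ by a smooth scheme with the same generic fibre and the same $\mathcal O_r$-points for all $r$. The order of the form is constant on each component of the special fibre.
* The volume is then a fixed combination of numbers of points modulo $\pi^N$, with coefficients that are powers of $q^r$.
* These numbers count $\mathbb F_{q^r}$-points of schemes of finite type [G], so they are exponential by Dwork's theorem [D].

Fix $F$ with nonzero leading coefficient, its monic multiple $f$, and $\xi\in H_F$. Put $V_r=\operatorname{vol}\mathrm{SL}_n(\mathcal O_r)$, and compute all lattice counts over $K_r$.

Let $v$ represent $\xi$. Then $V_r\,\ell_F^\sigma(\xi)$ is the volume of the set of $h\in\mathrm{SL}_n(K_r)$ for which $hvh^T$ is $\sigma$-even. By §2.1, these $h$ are bounded independently of $r$. So this function of $r$ is exponential.

Next, $V_r\,\widehat{\ell_F^\tau}(\xi)$ is the integral of $(\delta(v),\xi)$ over the $\tau$-even pencils with $d(v(x))=\tau F$, for an invariant top form on that orbit. Choose $g\in K[x]$ of degree $n+1$ with $g(\theta_f)\sim\xi$, and let $w$ have type $(g,1)$.

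The form $M=v*w$ has even rank and trivial discriminant. Its Weil index is therefore its Clifford invariant, which is unchanged by scaling. By (2.4),
$$(\delta(v),\xi)=(\pm1)^r\,\gamma(M),$$
with a fixed sign. The entries of $M$ are bounded and its determinant is constant. So (W1) computes $\gamma(M)$ on a lattice $\pi^{-N}\mathcal O_r^{n(n+1)}$, with $N$ independent of $v$ and $r$.

Average over unit multiples of $M$. This shows that $(1-q^{-r})\gamma(M)$ is a fixed power of $q^r$ times
$$\operatorname{vol}\{y:\tfrac12M[y]\in\mathcal O_r\}-q^{-r}\operatorname{vol}\{y:\tfrac12M[y]\in\pi^{-1}\mathcal O_r\},$$
where $y$ ranges over that lattice. Hence $(1-q^{-r})V_r\,\widehat{\ell_F^\tau}(\xi)$ is exponential.

So the difference of the two sides of Theorem 2, multiplied by $(1-q^{-r})V_r$, is exponential. It vanishes for large $r$ by §6, since $n$ and $e$ do not change. Therefore it vanishes for $r=1$. This proves Theorem 2. ∎

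## 8. Proof of Theorem 1

Let $K$ be a number field. The stabilizer of a pair is $M=\ker(N:\operatorname{Res}_{L/K}\mu_2\to\mu_2)$. Since $n$ is odd, $M$ is self-dual, $H^1(K,M)=H_F$, and the local Tate pairing is the Hilbert symbol. Every class is represented by an orbit, both locally and globally, and $\mathrm{SL}_n$ has class number one.

We use O'Dorney's local-to-global reflection engine [O1, Theorem 2.26 and Lemma 2.23], which is Poisson summation for Poitou–Tate duality. In this setting it says the following. Suppose the weighted local counts satisfy $\widehat{\ell^{(1)}_v}=c_v\ell^{(2)}_v$ at every place, with the transform normalized by $1/|H^0(K_v,M)|$. Then the weighted orbit counts satisfy $h^{(1)}=\big(\prod_vc_v\big)h^{(2)}$.

Take $h^{(1)}=h^\sigma(F)$ and $h^{(2)}=h^\tau_+(F)$. At the finite places, Theorem 2 gives $c_v=|\tau|_v^{1-n}$. The product of these constants is $|N_{K/\mathbb Q}\tau|^{n-1}$.

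At an infinite place, $\ell_v^{(1)}=1$ and $\ell_v^{(2)}$ is the indicator of the trivial class. So $c_v=|H^1(K_v,M)|/|H^0(K_v,M)|$. This equals $2^{1-n}$ at a complex place. At a real place where $F$ has $r_1$ real roots and $r_2$ nonreal pairs, it equals $2^{r_1-1}/2^{r_1+r_2-1}=2^{-r_2}$. Multiplying the constants proves Theorem 1. ∎
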